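\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\al}{\alpha}
\newcommand{\e}{\varepsilon}
\newcommand{\ka}{\kappa}
\newcommand{\om}{\omega}
\newcommand{\De}{\Delta}
\newcommand{\p}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\les}{\lesssim}
\newcommand{\wto}{\rightharpoonup}
\newcommand{\re}{\mathop{\mathrm{Re}}}
\newcommand{\im}{\mathop{\mathrm{Im}}}
\def\norm#1{\|#1\|}
\def\jb#1{\langle#1\rangle}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\begin{document}

\title[Global subsonic limit]{Radiation estimates and the global subsonic limit for the 3D Zakharov system}
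\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the subsonic limit from the 3D Zakharov system to the focusing cubic Schr\"odinger equation holds uniformly for all time in the energy space if and only if the limiting solution scatters. No smallness, symmetry, angular regularity or preparation of the data is assumed. We also show that every element of the energy space is the final state of a solution, and that all scattering solutions are stable. The proofs rest on a decay estimate for the radiation of arbitrary bounded solutions, which is uniform in the sound speed.
\end{abstract}

\maketitle

\section{Introduction}

This paper studies the long time behavior of the 3D Zakharov system in the full energy space. We first prove a decay estimate for the radiation of an arbitrary bounded solution, with constants independent of the sound speed. We then use it to determine exactly when the subsonic limit is valid for all time, and to solve the final state problem for all data of finite energy.

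\subsubsection*{Radiation estimates}
The Zakharov system \cite{Zak} for Langmuir waves reads
\begin{equation}\label{eq:Zak}
i\p_tu+\De u=nu,\qquad \al^{-2}\p_t^2n-\De n=\De|u|^2,
\end{equation}
where $(u,n):\R^{1+3}\to\C\times\R$ and $\al>0$ is the ion sound speed. (The sign convention of \cite{GLNW} corresponds to $(\bar u,-n)$.) With $D=\sqrt{-\De}$, put
\[
N=n-i\al^{-1}D^{-1}\p_tn,\qquad V=N+|u|^2.
\]
The wave equation then takes either of the forms
\begin{equation}\label{eq:wave}
\p_tN=i\al D(N+|u|^2),\qquad \p_tV=i\al DV+\p_t|u|^2.
\end{equation}
We regard $(u,V)$ as the unknown in the energy space $\cH=H^1\times L^2$, normed by
\[
\norm{(u,V)}^2=\norm{u}_2^2+\norm{\na u}_2^2+\tfrac12\norm{V}_2^2.
\]
The mass $M=\norm u_2^2$ and the energy $E=\norm{\na u}_2^2-\frac12\norm u_4^4+\frac12\norm V_2^2$ are conserved, and hence so is
\begin{equation}\label{eq:action}
\cS(u,V):=M+E=\norm{(u,V)}^2-\tfrac12\norm u_4^4.
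\end{equation}
By Bourgain--Colliander \cite{BoCo}, the Cauchy problem is locally well-posed in $\cH$, and a solution can be continued as long as its norm stays bounded. By Masmoudi--Nakanishi \cite{MN2}, uniqueness holds even among solutions which are only weakly continuous in $\cH$.

The \emph{profile} of a solution is
\[
p(t)=(f(t),g(t)):=\big(e^{-it\De}u(t),\ e^{-i\al tD}V(t)\big).
\]
It has the same norm as $(u,V)(t)$. The solution \emph{scatters to $p_+$} as $t\to\infty$ if $p(t)\to p_+$ in $\cH$. In this case $\norm{u(t)}_4\to0$, so $V$ may be replaced by $N$, and this is the usual notion of scattering.

Scattering is known for small radial data \cite{GN}, for radial data in the potential well below the ground state \cite{GNW}, and for small data in weighted spaces \cite{HPS}. Guo--Lee--Nakanishi--Wang \cite{GLNW} obtained it for small data with one angular derivative; see also \cite{Guo}. The proofs in \cite{GN,GNW,GLNW,Guo} rely on Strichartz estimates which fail for general $L^2$ data, and they treat $\al$ as fixed.

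Our first result uses nothing but a bound on the energy norm. Let $\cD$ be the set of functions whose Fourier transform belongs to $C_c^\infty(\R^3\setminus\{0\})$.

\begin{thm}\label{thm1}
Let $A>0$ and $\Phi\in\cD\times\cD$. There is $C=C(A,\Phi)$ with the following property. If $\al\ge1$, $1\le t_1\le t_2$, and a solution of \eqref{eq:Zak} satisfies $\norm{p(t)}\le A$ on $[t_1,t_2]$, then
\begin{equation}\label{eq:rad}
|\jb{p(t_2)-p(t_1),\Phi}_\cH|\le Ct_1^{-1/80}.
\end{equation}
\end{thm}

In particular, the profile of every bounded global solution has a weak limit as $t\to\infty$. We call it the \emph{weak final state}.

For the Schr\"odinger component, \eqref{eq:rad} follows from Cook's argument \cite{Cook}. For the wave component that argument diverges logarithmically, since waves decay only like $1/t$ and some of the mass of $u$ may travel with the sound front.

To gain a power of $t$, we cut the test wave into angular packets as in \cite{SSS}. The local conservation of mass shows that only a few packets ever carry a substantial amount of mass. Their sum is small in $L^2$, so the a priori bound on $N$ controls them. Near each of the other packets, $u$ is almost a free wave for a long time, and one dimensional dispersion removes it from the front. The separate treatment of a few heavy tubes is in the spirit of Wolff \cite{Wolff}.

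\subsubsection*{Subsonic limit and scattering}
As $\al\to\infty$, the system \eqref{eq:Zak} formally reduces to
\begin{equation}\label{eq:NLS}
i\p_tU+\De U=-|U|^2U.
\end{equation}
The limit was justified for smooth data in \cite{SW,AA,OT,KPV}, and in the energy space by Masmoudi--Nakanishi \cite{MN}; see also the recent work \cite{JSW}. To our knowledge, all of these results concern bounded time intervals.

A global limit is known for the nonrelativistic limit of Klein--Gordon equations \cite{Nak2}, where uniform space-time estimates are available. For \eqref{eq:Zak}, the iteration of the Duhamel formula is not uniformly bounded in the energy space, even locally in time \cite[Theorem 10.1]{MN}. Guo--Nakanishi \cite{GN2} point to this obstacle when they leave open whether the global dynamics is uniform as $\al\to\infty$, already for radial data.

We say that $U$ scatters if $e^{-it\De}U(t)$ converges in $H^1$. Our main result is the following.

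\begin{thm}\label{thm2}
Let $U\in C([0,\infty);H^1(\R^3))$ solve \eqref{eq:NLS}, and let $g_0\in L^2(\R^3)$. The following are equivalent.
\begin{enumerate}
\item[(a)] $U$ scatters as $t\to\infty$.
\item[(b)] Whenever $\al_k\to\infty$ and $(u_k,V_k)(0)\to(U(0),g_0)$ in $\cH$, the solutions of \eqref{eq:Zak} with $\al=\al_k$ exist on $[0,\infty)$ for large $k$, and
\begin{equation}\label{eq:limit}
\sup_{t\ge0}\Big(\norm{u_k(t)-U(t)}_{H^1}+\norm{V_k(t)-e^{i\al_ktD}g_0}_{L^2}\Big)\to0.
\end{equation}
\end{enumerate}
\end{thm}

Thus $n_k$ is approximated in $L^2$, for all time, by $-|U|^2$ plus a free sound wave of arbitrary size. Let $Q$ be the ground state of \eqref{eq:NLS}. By Duyckaerts--Holmer--Roudenko \cite{DHR}, condition (a) holds whenever the product of the mass and the energy of $U$ is below that of $Q$ and $\norm{U(0)}_2\norm{\na U(0)}_2<\norm Q_2\norm{\na Q}_2$. It also holds for data of arbitrarily large mass and energy, for instance $e^{iT\De}\varphi$ with $\varphi\in H^1$ and $T$ large.

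The same method gives new information for fixed $\al$. Solutions with a prescribed final state have been constructed for smooth decaying data \cite{OT2,Shi,GV}, for radial data \cite{GNW}, for small data with angular regularity \cite{GLNW}, and for almost all randomized data \cite{Spitz}. For existence, none of these restrictions is needed.

\begin{thm}\label{thm3}
Let $\al>0$.
\begin{enumerate}
\item[(a)] For every $p_+\in\cH$ there is a solution of \eqref{eq:Zak} on some interval $[T,\infty)$ which scatters to $p_+$. The time $T$ can be chosen independent of $\al\ge1$.
\item[(b)] Let $(u,V)$ be a solution on $[0,\infty)$ which scatters. For every $\e>0$ there is $\delta>0$ such that each solution with data $\delta$-close to $(u,V)(0)$ in $\cH$ exists on $[0,\infty)$ and stays $\e$-close to $(u,V)(t)$ for all $t\ge0$.
\end{enumerate}
\end{thm}

In particular, the scattering solutions of \cite{GN,GNW,GLNW} are stable under all perturbations of small energy norm. We can also pass to the limit in the whole scattering process.

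\begin{cor}\label{cor}
Let $U\in C(\R;H^1)$ solve \eqref{eq:NLS} and scatter to $f_\pm$ as $t\to\pm\infty$, and let $g_0\in L^2$. For each $\al\ge1$, let $p^\al$ be the profile of any solution of \eqref{eq:Zak} which scatters to $(f_-,g_0)$ as $t\to-\infty$. Then this solution is global for large $\al$, and
\[
\lim_{\al\to\infty}\ \sup_{t\in\R}\norm{p^\al(t)-(e^{-it\De}U(t),g_0)}=0.
\]
In particular, its weak final state converges strongly to $(f_+,g_0)$.
\end{cor}

The argument extends to the energy critical dimension $d=4$. Let $W=(1+|x|^2/8)^{-1}$, and let $\mathcal W\subset H^1(\R^4)\times L^2(\R^4)$ be the open set of data with
\[
E<\tfrac12\norm W_4^4,\qquad \norm N_2<\norm W_4^2.
\]
For every $\al$, the solutions with data in $\mathcal W$ are global by Candy--Herr--Nakanishi \cite{CHN}, and they scatter by Candy--Nakanishi \cite{CN}.

\begin{thm}\label{thm4}
Let $d=4$ and $(u_0,g_0)\in\mathcal W$. Let $U$ be the solution of \eqref{eq:NLS} with $U(0)=u_0$. Then $U$ scatters to some $f_+\in H^1$, and statement {\rm(b)} of Theorem \ref{thm2} holds. In particular, the final states of $(u_k,V_k)$ converge to $(f_+,g_0)$ in $\cH$.
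\end{thm}

The passage from Theorem \ref{thm1} to these results uses no space-time estimate for \eqref{eq:Zak}. After a large time, which is independent of $\al$, the profile is almost constant in the weak topology. The conservation of $\cS$ turns this into almost constancy in norm. The idea of recovering strong convergence from conservation laws appears in \cite{Nak1} for the final state problem and in \cite{MN} for singular limits.

\begin{rem}
For $d=3$ and finite $\al$, we do not prove that the solutions in Theorem \ref{thm2} themselves scatter, nor that the solution in Theorem \ref{thm3} (a) is unique. Asymptotic completeness without symmetry is listed as open in \cite{CN,GN2}, even for small data. Theorem \ref{thm2} does show that the distance of the profile from a fixed state, for large times, tends to zero as $\al\to\infty$.
\end{rem}

\subsubsection*{Notations}
The following conventions are used throughout.

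\noindent$\bullet$ $\norm\cdot_r$ is the $L^r_x$ norm, $(f|g)=\int f\bar g\,dx$, and $\jb x=(1+|x|^2)^{1/2}$.

\noindent$\bullet$ $\jb{\cdot,\cdot}_\cH$ is the real inner product associated with $\norm\cdot$, and $\wto$ denotes weak convergence.

\noindent$\bullet$ $j=\im(\bar u\na u)$. Every solution satisfies $\p_t|u|^2=-2\na\cdot j$.

\noindent$\bullet$ For $\varphi\in\cD$ we use the standard decay estimates
\begin{equation}\label{eq:decay}
\norm{e^{it\De}\varphi}_\infty\les\jb t^{-d/2},\qquad \norm{e^{itD}\varphi}_\infty\les\jb t^{-(d-1)/2}.
\end{equation}

\noindent$\bullet$ The map $(u,n)\mapsto(\lambda u,\lambda^2n)(\lambda^2t,\lambda x)$ changes $\al$ into $\lambda\al$. We may therefore always assume $\al\ge1$.

\noindent$\bullet$ The time reversal $(u,V)(t)\mapsto(\bar u,\bar V)(-t)$ preserves \eqref{eq:Zak} and sends $p(t)$ to $\bar p(-t)$.

\section{Radiation Estimates}

This section is devoted to Theorem \ref{thm1}. Write $\Phi=(\varphi,\psi)$. Implicit constants may depend on $A$ and $\Phi$, but not on $\al\ge1$. The assumption gives
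\[
\norm{u(t)}_{H^1}+\norm{N(t)}_2\les1.
\]

We begin with some reductions. Let $\tilde\varphi=(1-\De)\varphi\in\cD$. By \eqref{eq:decay},
\begin{equation}\label{eq:cook}
\Big|\frac d{dt}(f|\tilde\varphi)\Big|=|(nu|e^{it\De}\tilde\varphi)|\le\norm n_2\norm u_2\norm{e^{it\De}\tilde\varphi}_\infty\les t^{-3/2}.
\end{equation}
This settles the first component.

For the second, put $\Psi(t)=e^{i\al tD}\psi$. Then $(g|\psi)=(N|\Psi)+(|u|^2|\Psi)$, and the last term is $O(t^{-1})$. After a dyadic summation in time, it remains to show that
\begin{equation}\label{eq:goal}
\Big|\big[(N|\Psi)\big]_{t_1}^{t_2}\Big|\les T^{-1/80}\qquad\text{if } I:=[t_1,t_2]\subset[T,2T].
\end{equation}
The left side is bounded, so we may assume that $T$ is large. By \eqref{eq:wave}, for every $\psi'\in\cD$ we have
\begin{equation}\label{eq:duh}
\frac d{dt}(N|e^{i\al tD}\psi')=i\al\,(|u|^2|De^{i\al tD}\psi').
\end{equation}

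Set $R=\al T\ge T$, and let $\{\om_\ka\}$ be a maximal $R^{-1/2}$-separated subset of the unit sphere. It has $O(R)$ elements. Choose a nonnegative partition of unity $\{\chi_\ka\}$ on the sphere, with $\chi_\ka$ supported in $|\om-\om_\ka|\le2R^{-1/2}$ and with derivatives of order $m$ bounded by $C_mR^{m/2}$. Define
\[
\widehat{\psi_\ka}(\xi)=\chi_\ka(-\xi/|\xi|)\widehat\psi(\xi),\qquad
s_\ka=x\cdot\om_\ka-\al t,\qquad x_\ka'=x-(x\cdot\om_\ka)\om_\ka.
\]
Fix $\beta\in C_c^\infty((\frac14,4))$ with $0\le\beta\le1$ and $\beta=1$ on $[\frac12,3]$. We introduce the time independent weights
\[
\tilde\zeta_\ka(x)=1_{[1/4,4]}\Big(\frac{x\cdot\om_\ka}R\Big)\jb{R^{-1/2}x'_\ka}^{-2},\qquad
\zeta_\ka(x)=\beta\Big(\frac{x\cdot\om_\ka}R\Big)\tilde\zeta_\ka(x).
\]

\begin{lem}[Wave packets]\label{lem:packet}
We have $0\le\zeta_\ka\le\tilde\zeta_\ka\le1$ and
\begin{equation}\label{eq:weights}
\sum_\ka\tilde\zeta_\ka^2\les1,\qquad |\na\zeta_\ka|+|\De\zeta_\ka|\les R^{-1/2}\tilde\zeta_\ka.
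\end{equation}
Moreover, for $T\le t\le2T$,
\begin{equation}\label{eq:packet}
|De^{i\al tD}\psi_\ka(x)|\les R^{-1}\jb{s_\ka}^{-2}\zeta_\ka(x)^4+R^{-5}.
\end{equation}
\end{lem}

\begin{proof}
The derivative bounds follow from the definition. Let $\vartheta_\ka$ be the angle between $x$ and $\om_\ka$. If $\tilde\zeta_\ka(x)\ne0$, then
\[
|x'_\ka|=(x\cdot\om_\ka)\tan\vartheta_\ka\ge R\vartheta_\ka/4.
\]
Hence $\sum_\ka\tilde\zeta_\ka^2\les\sum_\ka\jb{R^{1/2}\vartheta_\ka}^{-4}\les1$.

For \eqref{eq:packet}, rotate so that $\om_\ka=e_1$ and write $\xi=(-k,R^{-1/2}\eta)$. On the support of $\widehat{\psi_\ka}$ we have $k\sim1$ and $|\eta|\les1$. Then
\[
De^{i\al tD}\psi_\ka(x)=cR^{-1}\int e^{i(-ks_\ka+R^{-1/2}x_\ka'\cdot\eta)}a(k,\eta)\,dk\,d\eta,
\]
where $a=e^{i\al t(|\xi|-k)}|\xi|\widehat{\psi_\ka}(\xi)$. Since
\[
\al t(|\xi|-k)=\frac tT\,\frac{|\eta|^2}{|\xi|+k},
\]
all derivatives of $a$ in $(k,\eta)$ are bounded uniformly. Integration by parts gives
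\[
|De^{i\al tD}\psi_\ka(x)|\les R^{-1}\jb{s_\ka}^{-4}\jb{R^{-1/2}x'_\ka}^{-8}.
\]
At the points where $\beta(x\cdot\om_\ka/R)\ne1$ we have $|s_\ka|\ge R/2$, because $R\le\al t\le2R$. This proves \eqref{eq:packet}.
\end{proof}

The next lemma says that a free Schr\"odinger wave cannot stay near a moving plane.

\begin{lem}[Escape from the front]\label{lem:1d}
For every interval $J$, every $\ka$ and every $h\in L^2(\R^3)$,
\[
\int_J\int_{\R^3}\jb{s_\ka}^{-2}|e^{it\De}h|^2\,dx\,dt\les|J|^{1/2}\norm h_2^2.
\]
\end{lem}

\begin{proof}
Take $\om_\ka=e_1$. The evolution in $x'=(x_2,x_3)$ is unitary on $L^2_{x'}$, and $\int\jb{s_\ka}^{-2}dx_1\les1$. By H\"older's and Minkowski's inequalities, the left side is bounded by a constant times
\[
|J|^{1/2}\norm{e^{it\p_1^2}h}^2_{L^4_tL^\infty_{x_1}L^2_{x'}}\le|J|^{1/2}\norm{e^{it\p_1^2}h}^2_{L^2_{x'}L^4_tL^\infty_{x_1}}.
\]
The one dimensional Strichartz estimate in $L^4_tL^\infty_{x_1}$ completes the proof.
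\end{proof}

\begin{proof}[Proof of \eqref{eq:goal}]
Call $\ka$ \emph{heavy} if $\sup_{t\in I}\norm{\zeta_\ka u(t)}_2^2>T^{-1/4}$, and \emph{light} otherwise. Split $\psi=\psi_h+\psi_l$ accordingly.

{\bf Step 1: the heavy packets.}
We have $\frac d{dt}\norm{\zeta_\ka u}_2^2=2\int\na(\zeta_\ka^2)\cdot j\,dx$. By \eqref{eq:weights},
\[
\sum_\ka\Big|\frac d{dt}\norm{\zeta_\ka u}_2^2\Big|\les R^{-1/2}\norm u_2\norm{\na u}_2\les T^{-1/2}.
\]
Integrating over $I$, we get
\[
\sum_\ka\sup_{t\in I}\norm{\zeta_\ka u(t)}_2^2\les1+T^{1/2}.
\]
So there are $O(T^{3/4})$ heavy indices. Each $\widehat{\psi_\ka}$ is supported in a set of measure $O(R^{-1})$, and $|\widehat{\psi_h}|\le|\widehat\psi|$. Hence $\norm{\psi_h}_2^2\les T^{3/4}R^{-1}\le T^{-1/4}$, and
\begin{equation}\label{eq:heavy}
\sup_{t\in I}|(N|e^{i\al tD}\psi_h)|\les T^{-1/8}.
\end{equation}

{\bf Step 2: the equation near a light packet.}
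In the rest of the proof, all sums run over the light indices. Let $w_\ka=\zeta_\ka^2u$. Then
\[
(i\p_t+\De)w_\ka=nw_\ka+[\De,\zeta_\ka^2]u.
\]
For light $\ka$ and $t\in I$,
\[
\norm{\zeta_\ka u}_4\le\norm{\zeta_\ka u}_2^{1/4}\norm u_6^{3/4}\les T^{-1/32}.
\]
Together with \eqref{eq:weights}, this gives at each time in $I$
\begin{align*}
\sum_\ka\norm{nw_\ka}_{4/3}^2&\le\sum_\ka\norm{\zeta_\ka n}_2^2\norm{\zeta_\ka u}_4^2\les T^{-1/16},\\
\sum_\ka\norm{[\De,\zeta_\ka^2]u}_2^2&\les R^{-1}\norm u_{H^1}^2\les T^{-1}.
\end{align*}

Let $J\subset I$ be an interval of length at most $L:=T^{1/40}$, with left endpoint $t_J$. Write
\[
w_\ka(t)=e^{i(t-t_J)\De}w_\ka(t_J)+r_\ka(t).
\]
The inhomogeneous Strichartz estimate, with the dual pairs $L^{8/5}_tL^{4/3}_x$ and $L^1_tL^2_x$, and H\"older's inequality in time yield
\begin{align*}
\sum_\ka\norm{r_\ka}^2_{L^\infty_JL^2}
&\les L^{1/4}\int_J\sum_\ka\norm{nw_\ka}_{4/3}^2\,dt+L\int_J\sum_\ka\norm{[\De,\zeta_\ka^2]u}_2^2\,dt\\
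&\les L^2T^{-1/16}.
\end{align*}
We apply Lemma \ref{lem:1d} to the free part, using $\sum_\ka\norm{w_\ka(t_J)}_2^2\les1$, and obtain
\begin{equation}\label{eq:J}
\sum_\ka\int_J\int\jb{s_\ka}^{-2}|w_\ka|^2\,dx\,dt\les L^{1/2}+L^3T^{-1/16}.
\end{equation}

{\bf Step 3: the light packets.}
The interval $I$ is a union of $O(T/L)$ intervals $J$ as above. Since $\al/R=1/T$, we deduce from \eqref{eq:duh}, \eqref{eq:packet} and \eqref{eq:J} that
\begin{align*}
\Big|\big[(N|e^{i\al tD}\psi_l)\big]_{t_1}^{t_2}\Big|
&\les\frac1T\sum_\ka\int_I\int\jb{s_\ka}^{-2}|w_\ka|^2\,dx\,dt+\al T\cdot R\cdot R^{-5}\\
&\les L^{-1/2}+L^2T^{-1/16}+R^{-3}\les T^{-1/80}.
\end{align*}
With \eqref{eq:heavy}, this proves \eqref{eq:goal}, and hence Theorem \ref{thm1}.
\end{proof}

\section{Subsonic limit and scattering}

We now prove the remaining results. The dimension is $d=3$, except in the last subsection. We use the standard $H^1$ theory for \eqref{eq:NLS}: local well-posedness, conservation of mass and energy, and uniqueness of weak solutions in $L^\infty_tH^1(\R^3)$ (see \cite{Caz}).

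By the Sobolev inequality, we can fix $0<\e_0\le1$ such that
\begin{equation}\label{eq:eps0}
8\norm h_4^4\le\norm h_{H^1}^2\qquad\text{if }\norm h_{H^1}\le2\e_0.
\end{equation}

\subsection{Stability at infinite time}
The point of the next proposition is that $T$ and $\delta$ depend neither on $\al$ nor on $t_0$.

\begin{prop}\label{prop:inf}
Let $p_+=(f_+,g_+)\in\cH$ and $0<\e\le\e_0$. There are $T=T(\e)\ge1$ and $\delta=\delta(\e)>0$, depending only on $\e$ and $p_+$, with the following property. Suppose that $\al\ge1$ and that a solution of \eqref{eq:Zak} satisfies $\norm{p(t_0)-p_+}\le\delta$ at some time $t_0\ge T$. Then it exists on $[T,\infty)$, and $\norm{p(t)-p_+}\le\e$ for all $t\ge T$.
\end{prop}

\begin{proof}
Let $A=\norm{p_+}+1$ and $\delta=\e^2/(112A)$. Choose $\Phi\in\cD\times\cD$ with $\norm{\Phi-p_+}\le\delta$. Then take $T$ so large that
\[
C(A,\Phi)T^{-1/80}\le\delta,\qquad \sup_{t\ge T}\norm{e^{it\De}f_+}_4\le\delta.
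\]
Put $X(t)=\norm{p(t)-p_+}$. Let $I\subset[T,\infty)$ be an interval containing $t_0$ on which the solution exists and $X\le\e$. For $t\in I$, Theorem \ref{thm1} gives
\begin{align*}
|\jb{p(t)-p_+,p_+}_\cH|&\le|\jb{p(t)-p(t_0),\Phi}_\cH|+\delta\norm{p(t)-p(t_0)}+\delta\norm{p_+}\\
&\le4A\delta.
\end{align*}
By \eqref{eq:eps0} we have $\frac12\norm{u(t)}_4^4\le4\delta^4+\frac12X(t)^2$. The conservation of \eqref{eq:action} then implies
\[
\norm{p(t)}^2\le\norm{p(t_0)}^2+\tfrac12\norm{u(t)}_4^4\le\norm{p_+}^2+6A\delta+\tfrac12X(t)^2.
\]
Therefore
\[
X(t)^2=\norm{p(t)}^2-\norm{p_+}^2-2\jb{p(t)-p_+,p_+}_\cH\le14A\delta+\tfrac12X(t)^2,
\]
so $X\le\e/2$ on $I$. By continuity and the continuation criterion, we can take $I=[T,\infty)$.
\end{proof}

By time reversal, the same statement holds at $t=-\infty$.

\subsection{The limit on bounded intervals}
The convergence on compact intervals is due to Masmoudi--Nakanishi \cite{MN}. We need it in terms of profiles, with an arbitrary initial time, and in a form that extends to $d=4$. We therefore include a proof.

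\begin{lem}[Weak limits]\label{lem:weak}
Let $\al_k\to\infty$. Let $(u_k,V_k)$ be solutions of \eqref{eq:Zak} with $\al=\al_k$ on $I_k=[t_0,t_k]$, bounded in $\cH$ uniformly in $k$, and suppose $t_k\to t_*<\infty$. Then $g_k(t_k)-g_k(t_0)\wto0$ in $L^2$. Moreover, there are a subsequence and a weakly continuous solution $\tilde U:[t_0,t_*]\to H^1$ of \eqref{eq:NLS} such that
\[
u_k(s_k)\wto\tilde U(s)\ \text{ in }H^1\qquad\text{whenever } s_k\in I_k,\ s_k\to s.
\]
\end{lem}

\begin{proof}
For $\psi\in\cD$, \eqref{eq:wave} and \eqref{eq:decay} give
\[
\Big|\frac d{dt}(g_k|\psi)\Big|=2\Big|\int j_k\cdot\overline{\na e^{i\al_ktD}\psi}\,dx\Big|\les\jb{\al_kt}^{-1}.
\]
The integral of the right side over a bounded interval tends to zero. This proves the first claim.

Extend $u_k$ as a constant for $t\ge t_k$. These functions are bounded in $H^1$ and uniformly Lipschitz in $H^{-1}$. Along a subsequence they converge, uniformly in $t$, weakly in $H^1$ and strongly in $L^2_{loc}$, to some $\tilde U$.

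The imaginary part of \eqref{eq:wave} reads
\[
D(n_k+|u_k|^2)=\al_k^{-1}\p_t\im N_k.
\]
Test this against $\theta(t)\psi(x)$ with $\theta\in C_c^\infty((t_0,t_*))$ and $\psi\in\cD$. Since $n_k+|u_k|^2$ is bounded in $L^\infty_tL^2$, it tends weakly-$*$ to zero. Hence $n_ku_k\to-|\tilde U|^2\tilde U$ in distributions, and $\tilde U$ solves \eqref{eq:NLS}.
\end{proof}

\begin{lem}[From weak to strong convergence]\label{lem:strong}
Suppose that $(v_k,h_k)\wto(v,h)$ in $\cH$ and $\cS(v_k,h_k)\to\cS(v,h)$. If $X_k:=\norm{(v_k-v,h_k-h)}$ satisfies $\limsup X_k\le\e_0$, then $X_k\to0$.
\end{lem}

\begin{proof}
Every subsequence has a further subsequence along which $v_k\to v$ almost everywhere. Along it, the Brezis--Lieb lemma \cite{BL} and \eqref{eq:eps0} give
\[
\cS(v_k,h_k)-\cS(v,h)=X_k^2-\tfrac12\norm{v_k-v}_4^4+o(1)\ge\tfrac12X_k^2+o(1).\qedhere
\]
\end{proof}

\begin{prop}\label{prop:loc}
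Let $U\in C(I;H^1)$ solve \eqref{eq:NLS} on a compact interval $I\ni t_0$, let $g_0\in L^2$, and put $P(t)=(e^{-it\De}U(t),g_0)$. Suppose that $\al_k\to\infty$ and $p_k(t_0)\to P(t_0)$ in $\cH$. Then the corresponding solutions of \eqref{eq:Zak} exist on $I$ for large $k$, and $\sup_I\norm{p_k-P}\to0$.
\end{prop}

\begin{proof}
By time reversal, we may assume that $t_0$ is the left endpoint of $I$. Put $X_k=\norm{p_k-P}$. If the conclusion fails, then by continuity and the continuation criterion there are $0<c\le\e_0$, a subsequence, and times $t_k\in I$ with $t_k\to t_*$, such that
\[
X_k\le c\ \text{ on }[t_0,t_k],\qquad X_k(t_k)=c.
\]
Apply Lemma \ref{lem:weak}. The limit satisfies $\tilde U(t_0)=U(t_0)$, so $\tilde U=U$ on $[t_0,t_*]$ by uniqueness. Thus $(u_k,g_k)(t_k)\wto(U(t_*),g_0)$.

Since $\norm{g_k}_2=\norm{V_k}_2$, the conservation laws give
\[
\cS\big((u_k,g_k)(t_k)\big)=\cS\big((u_k,g_k)(t_0)\big)\to\cS(U(t_0),g_0)=\cS(U(t_*),g_0).
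\]
By Lemma \ref{lem:strong}, $X_k(t_k)\to0$, which is a contradiction.
\end{proof}

\subsection{The global limit}
We recall a standard fact about \eqref{eq:NLS}.

\begin{lem}\label{lem:NLS}
If $U\in C([T,\infty);H^1)$ solves \eqref{eq:NLS} and $\norm{U(t)}_4\to0$ as $t\to\infty$, then $U$ scatters. A scattering solution is determined by its final state.
\end{lem}

\begin{proof}
By conservation of mass and energy, $U$ is bounded in $H^1$. Suppose $\norm{U(t)}_4\le\eta$ for $t\ge T_1$. For $T_2>T_1$, let $Z$ be the norm of $U$ in $L^{8/3}([T_1,T_2];W^{1,4})$. On this interval $\norm U_{L^8L^4}\le\eta^{2/3}Z^{1/3}$, so the Strichartz estimate gives
\[
Z\le C+C\norm U_{L^8L^4}^2Z\le C+C\eta^{4/3}Z^{5/3}.
\]
For small $\eta$, a continuity argument bounds $Z$ independently of $T_2$, and $U$ scatters.

Now let $U,U'$ scatter to the same state. Both tend to zero in $L^4$, so the bound above applies to both. On $[T_1,\infty)$ we have
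\[
\norm{U-U'}_{L^{8/3}L^4}\les\big(\norm U_{L^8L^4}^2+\norm{U'}_{L^8L^4}^2\big)\norm{U-U'}_{L^{8/3}L^4}.
\]
Taking $T_1$ large, we get $U=U'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
{\bf (a) implies (b).}
Let $U$ scatter to $f_+$, and put $p_+=(f_+,g_0)$ and $P(t)=(e^{-it\De}U(t),g_0)$. Given $0<\e\le\e_0$, take $T$ and $\delta\le\e$ from Proposition \ref{prop:inf}. Choose $T'\ge T$ such that $\norm{P(t)-p_+}\le\delta/2$ for $t\ge T'$.

By Proposition \ref{prop:loc}, for large $k$ the solution exists on $[0,T']$ and satisfies $\norm{p_k-P}\le\delta/2$ there. In particular $\norm{p_k(T')-p_+}\le\delta$. By Proposition \ref{prop:inf}, the solution is global forward in time, and $\norm{p_k-P}\le2\e$ on $[T',\infty)$. This proves \eqref{eq:limit}.

{\bf (b) implies (a).}
Let $\e>0$. By (b), there is $\delta>0$ with the following property. For $|\xi|\le\delta$ and $\al\ge1/\delta$, the solution of \eqref{eq:Zak} with data $(u,V)(0)=(e^{ix\cdot\xi}U(0),g_0)$ satisfies $\norm{u(t)-U(t)}_4\le\e$ for all $t\ge0$.

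Fix $\xi$ and $t$, and let $\al\to\infty$. By Proposition \ref{prop:loc} and the Galilean invariance of \eqref{eq:NLS}, $u(t)$ converges in $H^1$ to $e^{i(x\cdot\xi-t|\xi|^2)}U(t,x-2t\xi)$. It follows that
\[
\big\|\,|U(t,\cdot-y)|-|U(t,\cdot)|\,\big\|_4\le\e\qquad\text{for all }|y|\le2\delta t.
\]
Averaging over this ball and using Young's inequality, we obtain
\[
\norm{U(t)}_4\le\e+C(\delta t)^{-3/4}\norm{U(0)}_2.
\]
Hence $\norm{U(t)}_4\to0$, and $U$ scatters by Lemma \ref{lem:NLS}.
\end{proof}

\subsection{The final state problem}

\begin{proof}[Proof of Theorem \ref{thm3}]
By scaling we may assume $\al\ge1$.

(a) Let $T=T(\e_0)$ be as in Proposition \ref{prop:inf}. For each integer $k\ge T$, let $(u_k,V_k)$ be the solution with $p_k(k)=p_+$. It exists on $[T,\infty)$ and is bounded there, uniformly in $k$. Moreover, for each $0<\e\le\e_0$,
\begin{equation}\label{eq:tail}
\norm{p_k(t)-p_+}\le\e\qquad\text{if }k\ge T(\e)\text{ and }t\ge T(\e).
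\end{equation}

The time derivatives of $u_k$ and $N_k$ are bounded in $H^{-1}$. Along a subsequence, $(u_k,N_k)$ therefore converges weakly in $H^1\times L^2$, locally uniformly in $t$, and $u_k$ converges strongly in $L^4_{loc}$. This suffices to pass to the limit in $n_ku_k$ and $|u_k|^2$.

The limit is a bounded, weakly continuous solution of \eqref{eq:Zak} on $[T,\infty)$. By the uniqueness theorem of \cite{MN2}, it is the strong solution with the same data at $T$. The bound \eqref{eq:tail} passes to weak limits, so this solution scatters to $p_+$.

(b) Let $p_+$ be the final state of $(u,V)$. We repeat the proof that (a) implies (b) in Theorem \ref{thm2}, with $P$ equal to the profile of $(u,V)$. Continuous dependence on the data on $[0,T']$ takes the place of Proposition \ref{prop:loc}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Put $p_-=(f_-,g_0)$ and $P(t)=(e^{-it\De}U(t),g_0)$. We apply Proposition \ref{prop:inf} at $-\infty$, with $t_0$ very negative depending on $\al$. For each $0<\e\le\e_0$ we find $T(\e)$, independent of $\al$, such that the solution exists on $(-\infty,-T(\e)]$ and
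\begin{equation}\label{eq:in}
\norm{p^\al(t)-p_-}\le\e\qquad\text{for }t\le-T(\e).
\end{equation}
Fix $T\ge T(\e_0/2)$ with $\norm{P(-T)-p_-}\le\e_0/2$. We claim that $p^\al(-T)\to P(-T)$.

Take any sequence $\al\to\infty$. By Lemma \ref{lem:weak} and a diagonal argument, along a subsequence $u^\al(t)\wto\tilde U(t)$ for all $t\le-T$, where $\tilde U$ is a bounded solution of \eqref{eq:NLS}. By \eqref{eq:in}, $\tilde U$ scatters to $f_-$, so $\tilde U=U$ by Lemma \ref{lem:NLS}. Lemma \ref{lem:weak} also gives $g^\al(-T)-g^\al(t)\wto0$ for each fixed $t<-T$. Together with \eqref{eq:in}, this shows that $g^\al(-T)\wto g_0$.

Letting $t\to-\infty$ in the conservation laws, we find
\[
\cS(u^\al,V^\al)=\norm{p_-}^2=\cS(U,g_0).
\]
Since $\norm{p^\al(-T)-P(-T)}\le\e_0$, Lemma \ref{lem:strong} proves the claim.

Proposition \ref{prop:loc} now gives convergence on every compact interval. Near $-\infty$ we use \eqref{eq:in}, and near $+\infty$ we use Proposition \ref{prop:inf} as in the proof of Theorem \ref{thm2}. The last assertion follows from the weak lower semicontinuity of the norm.
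\end{proof}

\subsection{The four dimensional case}

\begin{proof}[Proof of Theorem \ref{thm4}]
Let $a=\norm W_4^2=\norm{\na W}_2$ and $N_0=g_0-|u_0|^2$. The sharp Sobolev inequality $\norm u_4^2\le a^{-1}\norm{\na u}_2^2$ gives
\[
\Big(1-\frac{\norm{N_0}_2}a\Big)\norm{\na u_0}_2^2+\frac12\norm{N_0}_2^2\le E<\frac{a^2}2.
\]
As $\norm{N_0}_2<a$, it follows that $\norm{\na u_0}_2<a$. We also have
\[
\norm{\na u_0}_2^2-\tfrac12\norm{u_0}_4^4\le E<\tfrac12a^2.
\]
Under these two conditions, Dodson's theorem \cite{Dod} states that $U$ is global and belongs to $L^6(\R^{1+4})$. Since $u_0\in H^1$, the Strichartz estimates imply that $U$ scatters in $H^1$.

For large $k$ the data lie in $\mathcal W$, so the solutions $(u_k,V_k)$ are global by \cite{CHN}. Thus no continuation criterion is needed. The proof that (a) implies (b) used $d=3$ in two other places.

The first is Theorem \ref{thm1}, which is immediate for $d=4$. The right side of \eqref{eq:cook} becomes $t^{-2}$. By \eqref{eq:decay}, the right side of \eqref{eq:duh} is $O(\al(\al t)^{-3/2})=O(t^{-3/2})$.

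The second is the identity $\tilde U=U$ in Proposition \ref{prop:loc}. There $h=\tilde U-U$ vanishes at $t_0$ and satisfies $\norm h_{L^\infty H^1}\le\e_0$. Since $U\in C(I;H^1)$ and $I$ is compact, we can write $U=U_1+U_2$ with $U_1\in L^\infty_{t,x}$ and $\norm{U_2}_{L^\infty L^4}\le\e_0$. On an interval $J$ starting at a time where $h=0$, the endpoint Strichartz estimate \cite{KT} gives
\[
\norm h_{L^\infty_JL^2\cap L^2_JL^4}\les|J|\,\norm{U_1}_{L^\infty_{t,x}}^2\norm h_{L^\infty_JL^2}+\e_0^2\norm h_{L^2_JL^4}.
\]
We fix $\e_0$ small enough from the start, and take $|J|$ small. Then $h=0$ on $J$, and by iteration on all of $[t_0,t_*]$.

Lemmas \ref{lem:weak} and \ref{lem:strong} and the rest of the argument use only the embedding $H^1\subset L^4$, which holds for $d=4$. This proves \eqref{eq:limit}. The solutions $(u_k,V_k)$ scatter by \cite{CN}, and letting $t\to\infty$ in \eqref{eq:limit} gives the convergence of their final states.
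\end{proof}

\begin{thebibliography}{99}

\bibitem{AA} H. Added and S. Added, Equations of Langmuir turbulence and nonlinear Schr\"odinger equation: smoothness and approximation, J. Funct. Anal. 79 (1988).

\bibitem{BoCo} J. Bourgain and J. Colliander, On wellposedness of the Zakharov system, Int. Math. Res. Not. (1996).

\bibitem{BL} H. Brezis and E. Lieb, A relation between pointwise convergence of functions and convergence of functionals, Proc. Amer. Math. Soc. 88 (1983).

\bibitem{CHN} T. Candy, S. Herr and K. Nakanishi, Global wellposedness for the energy-critical Zakharov system below the ground state, Adv. Math. 384 (2021).

\bibitem{CN} T. Candy and K. Nakanishi, Scattering for the 4D Zakharov system below the ground state, arXiv:2606.19634.

\bibitem{Caz} T. Cazenave, Semilinear Schr\"odinger Equations, Courant Lecture Notes 10, 2003.

\bibitem{Cook} J. M. Cook, Convergence to the M{\o}ller wave-matrix, J. Math. and Phys. 36 (1957).

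\bibitem{Dod} B. Dodson, Global well-posedness and scattering for the focusing, cubic Schr\"odinger equation in dimension $d=4$, Ann. Sci. \'Ec. Norm. Sup\'er. 52 (2019).

\bibitem{DHR} T. Duyckaerts, J. Holmer and S. Roudenko, Scattering for the non-radial 3D cubic nonlinear Schr\"odinger equation, Math. Res. Lett. 15 (2008).

\bibitem{GV} J. Ginibre and G. Velo, Scattering theory for the Zakharov system, Hokkaido Math. J. 35 (2006).

\bibitem{Guo} Z. Guo, Sharp spherically averaged Strichartz estimates for the Schr\"odinger equation, arXiv:1406.2525.

\bibitem{GLNW} Z. Guo, S. Lee, K. Nakanishi and C. Wang, Generalized Strichartz estimates and scattering for 3D Zakharov system, Comm. Math. Phys. 331 (2014).

\bibitem{GN} Z. Guo and K. Nakanishi, Small energy scattering for the Zakharov system with radial symmetry, Int. Math. Res. Not. (2014).

\bibitem{GN2} Z. Guo and K. Nakanishi, Global dynamics above the ground state energy for the 3D Zakharov system, arXiv:2608.14993.

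\bibitem{GNW} Z. Guo, K. Nakanishi and S. Wang, Global dynamics below the ground state energy for the Zakharov system in the 3D radial case, Adv. Math. 238 (2013).

\bibitem{HPS} Z. Hani, F. Pusateri and J. Shatah, Scattering for the Zakharov system in 3 dimensions, Comm. Math. Phys. 322 (2013).

\bibitem{JSW} R. Jia, J. Shen and Y. Wu, The subsonic limit of the 3D Zakharov system, arXiv:2607.12685.

\bibitem{KT} M. Keel and T. Tao, Endpoint Strichartz estimates, Amer. J. Math. 120 (1998).

\bibitem{KPV} C. Kenig, G. Ponce and L. Vega, On the Zakharov and Zakharov--Schulman systems, J. Funct. Anal. 127 (1995).

\bibitem{MN} N. Masmoudi and K. Nakanishi, Energy convergence for singular limits of Zakharov type systems, Invent. Math. 172 (2008).

\bibitem{MN2} N. Masmoudi and K. Nakanishi, Uniqueness of solutions for Zakharov systems, Funkcial. Ekvac. 52 (2009).

\bibitem{Nak1} K. Nakanishi, Asymptotically-free solutions for the short-range nonlinear Schr\"odinger equation, SIAM J. Math. Anal. 32 (2001).

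\bibitem{Nak2} K. Nakanishi, Nonrelativistic limit of scattering theory for nonlinear Klein--Gordon equations, J. Differential Equations 180 (2002).

\bibitem{OT} T. Ozawa and Y. Tsutsumi, The nonlinear Schr\"odinger limit and the initial layer of the Zakharov equations, Differential Integral Equations 5 (1992).

\bibitem{OT2} T. Ozawa and Y. Tsutsumi, Global existence and asymptotic behavior of solutions for the Zakharov equations in three space dimensions, Adv. Math. Sci. Appl. 3 (1993/94).

\bibitem{SW} S. Schochet and M. Weinstein, The nonlinear Schr\"odinger limit of the Zakharov equations governing Langmuir turbulence, Comm. Math. Phys. 106 (1986).

\bibitem{SSS} A. Seeger, C. Sogge and E. Stein, Regularity properties of Fourier integral operators, Ann. of Math. 134 (1991).

\bibitem{Shi} A. Shimomura, Scattering theory for Zakharov equations in three-dimensional space with large data, Commun. Contemp. Math. 6 (2004).

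\bibitem{Spitz} M. Spitz, Randomized final-state problem for the Zakharov system in dimension three, arXiv:2012.13297.

\bibitem{Wolff} T. Wolff, A sharp bilinear cone restriction estimate, Ann. of Math. 153 (2001).

\bibitem{Zak} V. E. Zakharov, Collapse of Langmuir waves, Sov. Phys. JETP 35 (1972).

\end{thebibliography}

\end{document}
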